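\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,framed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\claim}[2]{\begin{quote}\emph{(#1) #2}\end{quote}}

\begin{document}

\title{The class of $(P_7,C_4)$-free graphs: decomposition and coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is $(P_7,C_4)$-free if it has no induced path on seven vertices and no induced cycle on four vertices. We show that such graphs can be optimally colored in randomized polynomial time. Efficient algorithms were known when $C_5$ is also excluded, or when $P_7$ is replaced by $P_6$, and the problem was open even for $C_4$-free graphs of stability number at most three. The algorithm is a deterministic reduction to the exact matching problem. It rests on a decomposition theorem: a $(P_7,C_4)$-free graph with no clique-cutset and no large theta consists of boundedly many cliques, together with pairwise anticomplete pieces of a simple form.
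\end{abstract}

\section{Introduction}

All graphs considered here are finite and simple. A graph is \emph{$(H_1,\dots,H_m)$-free} if none of $H_1,\dots,H_m$ occurs in it as an induced subgraph. We write $P_n$, $C_n$, and $nK_1$ for the path, the cycle, and the edgeless graph on $n$ vertices. A \emph{$k$-coloring} assigns one of $k$ colors to each vertex so that adjacent vertices get different colors. The \emph{minimum coloring problem} asks for a $k$-coloring with $k$ as small as possible.

Cameron, Huang, Penev, and Sivaraman~\cite{CHPS} described the $(P_7,C_4,C_5)$-free graphs with no clique-cutset, and deduced an $O(n^3)$ coloring algorithm for $(P_7,C_4,C_5)$-free graphs. We prove that coloring remains tractable when $C_5$ is allowed.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a $(P_7,C_4)$-free graph $G$ and an integer $k$, returns either a $k$-coloring of $G$ or nothing. If $G$ is $k$-colorable, it returns a $k$-coloring with probability at least $1/2$.
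\end{theorem}

Thus minimum coloring is not NP-hard for this class unless $\mathrm{NP}=\mathrm{RP}$. Randomness is used only to solve instances of the exact matching problem~\cite{MVV}, and we do not obtain a deterministic algorithm. The degree of the polynomial comes from Ramsey's theorem and is very large.

Gaspers, Huang, and Paulusma~\cite{GHP} proved that coloring $(P_t,C_4)$-free graphs takes polynomial time for $t\le6$ and is NP-hard for $t\ge9$. They singled out $t=7$ as the natural next case. Karthick and Maffray~\cite{KM} gave a structure theorem for $t=6$. As far as randomized algorithms are concerned, Theorem~\ref{thm:main} leaves only $t=8$.

Since $P_7$ contains an induced $4K_1$, the theorem applies to $(4K_1,C_4)$-free graphs. This is one of the three minimal cases left open by Lozin and Malyshev~\cite{LM} among classes defined by forbidden four-vertex induced subgraphs. Algorithms were known when one of $C_5$, $C_6$, $P_6$ is also excluded; see~\cite{HJT,RT}. The theorem also applies to $P_7$-free graphs with no even hole.

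Many of the earlier algorithms rely on bounded clique-width, which fails already for $(4K_1,C_4)$-free graphs (see~\cite{RT}). We instead study the configurations that can be repeated many times in a graph with no clique-cutset. In Section~\ref{sec:dec}, this yields a decomposition into boundedly many cliques and pieces that we call beads. In Section~\ref{sec:col}, we use it to relax coloring to a matching problem with boundedly many counting constraints, and we show that Kempe exchanges turn any solution of the relaxation into a coloring. Beads resemble the pieces of the ``boilers'' of~\cite{KM}, and the rungs of Section~\ref{sec:theta} generalize the branches of the ``lanterns'' of~\cite{CHPS}.

\section{Terminology and notation}

Throughout, $G$ is $(P_7,C_4)$-free, and $\alpha(G)$ is its stability number. We write $u\sim v$ if $u$ and $v$ are adjacent. For a vertex or set $X$, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Two disjoint sets are \emph{complete} to each other if all edges between them are present, \emph{anticomplete} if none is, and \emph{mixed} otherwise. A vertex $u$ \emph{dominates} $v$ if $N[v]\subseteq N[u]$, and an edge is \emph{nested} if one end dominates the other. A \emph{hole} is an induced cycle of length at least four. A \emph{path through $D$} is an induced path with nonempty interior contained in $D$. We list a path by its vertices, and ``$P_7$'' and ``$C_4$'' always refer to induced subgraphs. The graph $\Theta_3^r$ consists of two nonadjacent vertices joined by $r$ three-edge paths with pairwise anticomplete interiors.

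Two consequences of $C_4$-freeness are used without comment. The common neighbors of two nonadjacent vertices form a clique, and the neighborhoods of the vertices of one clique in another clique form a chain under inclusion.

An \emph{atom} is a graph with no clique-cutset. If $C$ is a nonempty connected set in an atom and $N[C]\ne V(G)$, then $N(C)$ contains two nonadjacent vertices. By Tarjan's algorithm~\cite{Tarjan}, $k$-coloring a graph reduces in polynomial time to $k$-coloring at most $n$ induced subgraphs that are atoms. We use three further results.

\begin{theorem}[Hajebi and Spirkl~\cite{HS}]\label{thm:HS}
There is a constant $c$ such that every $(P_7,C_4)$-free graph has a tree decomposition in which every bag has stability number at most $c$.
\end{theorem}

\begin{theorem}[Haussler and Welzl~\cite{HW}]\label{thm:net}
For all $d$ and $\varepsilon>0$ there is $w$ such that, for every set system of VC-dimension at most $d$ on a finite probability space, some set of at most $w$ points meets all members of measure at least $\varepsilon$.
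\end{theorem}

\begin{theorem}[Mulmuley, Vazirani, and Vazirani~\cite{MVV}]\label{thm:MVV}
Fix $m$. Given a graph with edges labeled by $1,\dots,m$, and integers $n_1,\dots,n_m$, one can find in randomized polynomial time a matching with exactly $n_i$ edges of each label $i$, if one exists.
\end{theorem}

To obtain this form from exact-weight perfect matching, give label $i$ the weight $(n+1)^{i-1}$, and add $n$ new vertices joined to everything by edges of weight zero.

\paragraph{Arrays.}
``Bounded'' means bounded by a constant independent of $G$. The words ``many'' and ``long'' have their usual meaning in Ramsey arguments: the quantity in the conclusion exceeds any prescribed constant, provided the quantity in the hypothesis exceeds a suitable constant.

The following is a finite form of the indiscernible sequences of model theory. An \emph{array} consists of boundedly many \emph{elements} and, for each element $x$, vertices $x^1,\dots,x^N$ of $G$, called its \emph{copies}. We require that whether $x^i\sim y^j$ depends only on $x$, $y$, and the sign of $j-i$. In arrays, equal vertices count as adjacent. This is harmless, because no two vertices of $P_7$ or $C_4$ have the same closed neighborhood.

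All arrays will be long. By Ramsey's theorem, we may \emph{add elements} to an array: choose boundedly many further vertices for each index, and pass to a subsequence. Each argument uses boundedly many indices, and only their order matters. We therefore index copies by rational numbers, and in paths and adjacency statements we write $x$ for $x^0$.

An element $x$ is \emph{dense} if $x^0\sim x^1$, and \emph{sparse} otherwise. Two elements are \emph{complete}, \emph{anticomplete}, or \emph{mixed} according to the adjacency between all their copies. If $x,y$ are not anticomplete, then every copy of $x$ has a neighbor among the copies of $y$; if they are not complete, it has a nonneighbor there. We write $x\to y$ if $x^i\sim y^j$ for $i>j$ and $x^i\not\sim y^j$ for $i<j$.

\begin{lemma}\label{lem:array}
The following hold in every array.
\begin{enumerate}[(a)]
\item If $x,y$ are sparse, then $x^i\not\sim y^j$ for $i\ne j$.
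\item If $x,y$ are dense and mixed, then $x\to y$ or $y\to x$.
\item If $x,y,z$ are dense and $x\to y\to z$, then $x$ is anticomplete to $z$.
\item The dense elements mixed with a dense element $p$ fall into groups, such that elements of one group are complete and elements of different groups are anticomplete.
\end{enumerate}
\end{lemma}
\begin{proof}
If (a) or (b) fails, two copies of $x$ and two of $y$ form a $C_4$. For (c), an edge $x^iz^j$ forms a $C_4$ with an early and a late copy of $y$. Every oriented triangle contains a directed two-edge path, so by (b) and (c), no two of the elements in (d) are mixed. Suppose that $q,q',r$ are three of them, with $q'$ complete to $q$ and $r$, and $q$ anticomplete to $r$. Then $p^0$, copies of $q$ and $r$ adjacent to it, and a copy of $q'$ nonadjacent to it form a $C_4$.
\end{proof}

\section{A decomposition theorem for $(P_7,C_4)$-free graphs}\label{sec:dec}

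We first state the theorem, and then define the term that appears in it.

\begin{theorem}\label{thm:dec}
For every $r$ there is $\theta$ such that every $(P_7,C_4,\Theta_3^r)$-free atom $G$ contains a union $K$ of at most $\theta$ cliques for which every component of $G\setminus K$ is a bead.
\end{theorem}

A \emph{bead} is a connected set $D$ such that $N(D)$ has a partition into cliques $A,B,U$ with the following properties.
\begin{enumerate}[(B1)]
\item $A$ and $B$ are nonempty and anticomplete to each other, and $U$ is complete to $A\cup B\cup D$.
\item For every $a\in A$, the set $N(a)\cap D$ is a clique.
\item No induced $P_4$ of $G$ has three consecutive vertices in $D$.
\item If a vertex of $A$ is adjacent to exactly one end of an edge of $D$, then every vertex of $B$ is adjacent to an end of that edge.
\item Every vertex of $D$ with no neighbor in $A$ is complete to $B$.
\end{enumerate}
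We call $A$ and $B$ the \emph{sides} of $D$. In this section, $G$ is an atom.

\subsection{Flat arrays}

An array is \emph{flat} if it comes with a set $Z$ of bounded stability number and with distinct components $D^i$ of $G\setminus Z$, one for each index.

\begin{lemma}\label{lem:flat}
If $S$ is a set of sparse elements and $S^0$ is connected, then some long subarray is flat with $S^i\subseteq D^i$.
\end{lemma}
\begin{proof}
The sets $S^i$ are pairwise anticomplete. In the tree decomposition of Theorem~\ref{thm:HS}, each determines a subtree, and every node lies in at most $c$ of these subtrees. Hence either one bag separates many $S^i$ from each other, and we are done, or there are bags $B_1,B_2,\dots$ along a path of the tree such that, after renumbering, the subtree of $S^i$ lies strictly between $B_{i-1}$ and $B_i$.

Apply Ramsey's theorem to the following property of $i<l<m<j$: the sets $S^l,S^m$ lie in one component of $G\setminus(B_i\cup B_j)$. If it never holds, let $Z$ be the union of the first and last bags. If it always holds, join $S^l$ to $S^{l+1}$ by a path avoiding $B_{l-1}\cup B_{l+2}$, for every $l$. Paths whose indices differ by at least three are anticomplete. Together with the sets $S^l$, they induce a connected graph of large diameter, which contains a $P_7$.
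\end{proof}

We call this operation \emph{flattening at $S$}. In a flat array, elements chosen in $D^i$ are sparse, and elements chosen in $N(D^i)\subseteq Z$ are dense. We say that $x^i$ \emph{sees} $j$ if $j\ne i$ and $x^i$ has a neighbor in $D^j$. We may assume that whether $x^i$ is complete, anticomplete, or mixed to $D^j$ depends only on the sign of $j-i$. An element $x$ is \emph{far} if $x^0$ sees some index. It is \emph{private} if $x^0\in N(D^0)$ and $x$ is not far. A far element is \emph{outer} if it is anticomplete to some private element.

A flat array is \emph{tame} if, for any two nonadjacent vertices, only boundedly many $D^i$ contain neighbors of both. If $G$ is $\Theta_3^r$-free, then every flat array is tame. Indeed, for $x\not\sim y$, at most one $D^i$ contains a common neighbor of $x$ and $y$, and at most one contains the last three vertices of an induced $P_4$ starting at $x$. All other paths from $x$ to $y$ through the sets $D^i$ have three edges.

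\begin{lemma}\label{lem:far}
In a long tame array, any two far elements are complete.
\end{lemma}
\begin{proof}
Suppose that $a,b$ are far and not complete. By symmetry, $a^i\not\sim b^j$ for $i<j$. By tameness, copies of $a$ see only smaller indices, copies of $b$ see only larger indices, and $a\to b$. Put $a_l=a^{3l}$ and $b_l=b^{3l+1}$, so that $a_l\sim b_m$ exactly when $l>m$. Let $H_l$ be the clique of common neighbors of $a_l$ and $b_l$. It contains $a_m$ for $m>l$, and $b_m$ for $m<l$.

\claim{1}{We may assume that $l$ ranges over $0,\dots,N$, and that every vertex outside $H_0\cup H_N$ lies in at most one $H_l$.}

Otherwise, by Ramsey's theorem for $4$-tuples and after renumbering, there is for every $l$ a vertex $h_l\in(H_l\cap H_{l+1})\setminus(H_{l-1}\cup H_{l+2})$. It is adjacent to $b_{l-1}$ and $a_{l+2}$, hence to neither $a_{l-1}$ nor $b_{l+2}$. For $m\ge l+4$, the vertices $h_l,h_m$ are distinct, and they are nonadjacent because $h_l\,a_{m-1}\,b_{l+2}\,h_m$ is not a $C_4$. Consecutive $h_l$ are equal or adjacent. So these vertices induce a connected graph of large diameter. This proves (1).

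\medskip
Let $A=H_0$ and $B=H_N\setminus H_0$. Identify the vertices of $A\cup B$ with distinct real numbers, so that a vertex of $A$ is adjacent to a vertex of $B$ exactly when it is larger. Then $a_1<b_1<a_2<\dots<b_{N-1}$. The \emph{interval} of a component of $G\setminus(A\cup B)$ runs from its smallest neighbor in $A$ to its largest neighbor in $B$. If $x\in(a_1,b_{N-1})$ is not a vertex, then the vertices of $A$ above $x$ and those of $B$ below $x$ form a clique. This clique is not a cutset, so some interval contains $x$. Take a minimal family of intervals $(\alpha_i,\beta_i)$ covering all such $x$, in increasing order. Thus $\alpha_i<\alpha_{i+1}<\beta_i<\beta_{i+1}$ and $\beta_i<\alpha_{i+2}$. Let $I_i$ be the interior of a path from $\alpha_i$ to $\beta_i$ through the corresponding component.

\claim{2}{There are at most four such intervals.}

Suppose not. Let $L_i$ be the statement that $\alpha_i$ is complete to $I_{i-1}$, and $R_i$ the statement that $\beta_i$ is complete to $I_{i+1}$. Since $\alpha_{i+1}\not\sim\beta_i$, the statements $L_{i+1}$ and $R_i$ cannot both hold. For $2\le i\le4$, the path $\alpha_{i-1}\,\alpha_i\,I_i\,\beta_i\,\beta_{i+1}$ is induced. If $L_i$ fails, its first vertex can be replaced by two vertices of $\{\alpha_{i-1}\}\cup I_{i-1}$, and similarly for $R_i$. So one of $L_i,R_i$ holds, and both hold unless $|I_i|=1$.

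By symmetry, let $L_3$ hold. Then $R_2$ fails, so $L_2$ holds and $I_2$ is a single vertex. This vertex and $\beta_1$ are common neighbors of $\alpha_3$ and $\beta_2$, so they are adjacent. Thus $R_1$ holds, contrary to $L_2$. This proves (2).

\medskip
Hence, for some $i$, we have $\alpha_i<a_l<b_l<\beta_i$ for many $l$. Let $\Pi$ be the path $\alpha_i\,I_i\,\beta_i$. Keep many such $l$ for which $\Pi$ avoids $D^{3l+2}$, and for which each vertex of $\Pi$ has the same adjacency to $a_l$, $b_l$, and $D^{3l+2}$. By (1), no vertex of $\Pi$ is adjacent to both $a_l$ and $b_l$. So $\Pi$ is anticomplete to these components, since by tameness a vertex with neighbors in all of them is adjacent to a late $a_l$ and to an early $b_l$.

Take a minimal subpath of $\Pi$ from a neighbor of the $a_l$ to a neighbor of the $b_l$. If it has two vertices, it forms a $C_4$ with an edge $a_lb_m$. Otherwise, extend it by $a_l$ and a neighbor of $a_l$ in an earlier component, and by $b_l$ and a neighbor of $b_l$ in a later component. This gives a $P_7$.
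\end{proof}

\begin{lemma}\label{lem:bead}
In a long tame array, after adding elements and passing to a subarray, the following hold.
\begin{enumerate}[(a)]
\item If $x^i$ sees $j$, then $x^i$ is complete to $D^j$.
\item Every $D^i$ is a bead. Elements chosen in its side $A^i$ are private, and elements chosen in its side $B^i$ are outer. Private elements are pairwise complete, and anticomplete to all outer elements.
\item If a vertex of $A^0$ is adjacent to exactly one end of an edge of $D^0$, then every copy of every outer element is adjacent to an end of that edge. In particular, each such copy then sees all other indices.
\item A vertex of $D^0$ with no neighbor in $A^0$ is adjacent to $y^0$ for every outer element $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
A failure of any of these properties at one index is witnessed by boundedly many vertices, which we may add as elements. So we treat vertices of $N[D^0]$ as elements.

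\claim{1}{Of two nonadjacent vertices of $N(D^0)$, one is private and the other is far. There is no induced path $a\,d\,d'\,d''$ with $a$ private and $d,d',d''\in D^0$.}

Two such vertices $x,y$ are not both far, by Lemma~\ref{lem:far}. If both are private, we may assume that $x^i\not\sim y^j$ for $i\le j$. Extend a path from $x^2$ to $y^2$ through $D^2$ by $x^1$ and a neighbor in $D^1$, and by $y^3$ and a neighbor in $D^3$. This gives a $P_7$. Two copies of $a\,d\,d'\,d''$ would form an induced $P_8$. This proves (1).

\claim{2}{No vertex is mixed on many $D^i$. Consequently, (a) holds.}

Suppose that $x$ is, and make it an element whose copies are all equal. There is no induced path $x\,d\,d'\,d''$ into $D^0$, as two copies of it would form a $P_7$. Let $C$ be a component of $D^0\setminus N(x)$. Then $T=N(C)\cap D^0$ is nonempty and complete to $C$, so it is a clique. Pick $t\in T$.

Let $y\in N(C)\setminus D^0$, with a neighbor $w\in C$. If $y\not\sim x$, then $y$ is private, and $w^2\,y^2\,y^1\,w^1\,t^1\,x\,t^3\,w^3$ contains a $P_7$. So $y\sim x$, and hence $y$ is complete to $T$. Thus $N(C)\setminus D^0$ contains nonadjacent vertices $a,b$, both adjacent to $x$, with $a$ private. By (1), a path between them through $C$ has the form $a\,d\,e\,b$. Reversing the order of indices if necessary, we have $b\not\sim a^j$ for $j>0$. Then $b\not\sim d^j$ for $j>0$, as $x\,a^j\,d^j\,b$ is not a $C_4$. Now $e^1\,d^1\,a^1\,a\,d\,e\,b$ is a $P_7$ if $b\not\sim e^1$, and $d^2\,e^2\,b\,e^1\,d^1\,a^1\,a^3$ is one otherwise. This proves (2).

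\claim{3}{Let $a$ be private, and let $y$ be far and not anticomplete to $a$. Then $y^j\sim a^i$ whenever $y^j$ sees $i$. If $y^0\in N(D^0)$, then also $y^0\sim a^0$.}

If $y^j$ sees $i$ and $y^j\not\sim a^i$, then any neighbor $a^l$ of $y^j$ forms a $C_4$ with $y^j$, $a^i$, and a vertex of $D^i$. For the second statement, let $y^0$ see $-1$, and suppose that $y^0\not\sim a^0$. Then $y\to a$, so $y^0$ does not see $1$. As $a^{-1}$ is a common neighbor of $a^0$ and $y^0$, a path between them through $D^0$ has the form $a\,d\,e\,y$. Then $e^1\,d^1\,a^1\,a\,d\,e\,y$ is a $P_7$. This proves (3).

\medskip
Choose nonadjacent $a,b\in N(D^0)$, with $a$ private. By (3), they are anticomplete. We may assume that copies of $b$ see smaller indices, and we let $b^\infty$ be a copy later than all others under discussion.

Let $a'$ be private. By (1) and Lemma~\ref{lem:array}(b), $a'\sim a^l$ for some $l\ne0$. So $a'\not\sim b^\infty$, or we get a $C_4$ with a vertex of $D^l$. By (3), $b$ is anticomplete to $a'$. The same argument shows that every outer element is anticomplete to every private element. If $x\to y$ are private, with neighbors $d,e\in D^0$ respectively, then $x^0\,x^1\,d^1\,b^\infty\,e^3\,y^3\,y^4$ is a $P_7$. So private elements are pairwise complete.

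Put $A=N(D^0)\setminus N[b]$ and $B=N(D^0)\setminus N[a]$, and let $U$ be the rest of $N(D^0)$. Vertices of $A$ are private, those of $B$ are outer, and those of $U$ are far and not outer. Thus $A\cup U$ and $B\cup U$ are cliques, and $A$ is anticomplete to $B$. For $a'\in A$, the set $U\cup(N(a')\cap D^0)$ consists of common neighbors of $a'$ and $b^\infty$, so it is a clique. This gives (B2).

Suppose that $a'\,d\,e$ is an induced path with $a'\in A$ and $d,e\in D^0$, and that a copy $y^j$ of an outer element is adjacent to neither $d$ nor $e$. If $y^j$ sees distinct $l,m\ne0$, then $e\,d\,a'\,(a')^l\,d^l\,y^j\,d^m$ is a $P_7$. This gives (c) and (B4). Let $T$ be the set of vertices of $D^0$ with a neighbor in $A$.

\claim{4}{Every component $C$ of $D^0\setminus T$ is complete to $B\cup U$. Moreover, $N(C)\cap T$ is a clique complete to $C$, and one of its vertices has a nonneighbor in $B$.}

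By (1) and (B2), $N(C)\cap T$ is complete to $C$ and is a clique. So a nonadjacent pair in $N(C)$ consists of some $t\in T$ and $b'\in B$. By (B4), $b'$ is complete to $C$. Let $w\in C$ and $y\in B\cup U$ be nonadjacent. Then $y\sim t$ (by (B4) if $y\in B$), and $t\,w\,b'\,y$ is a $C_4$. This proves (4).

\medskip
This gives (B1) and (B5), and together with (c) it gives (d). It remains to exclude an induced path $x\,d\,d'\,d''$ with $d,d',d''\in D^0$. By (1), $x\notin A$, and clearly $x\notin U$. If $x\in B$, let $x$ see $j$; we extend the path to a $P_7$ by a neighbor of $a^j$ in $D^j$, then $a^j$, and then another copy of $a$. If $x\in T$, then by (B2), a neighbor of $x$ in $A$ contradicts (1). Finally, let $x$ lie in a component $C$ as in (4), with $t,b'$ as there. A neighbor $w\in D^0\setminus N[x]$ of $t$ would make $b'\,x\,t\,w$ a $C_4$ or a path of the kind just excluded. So $x$ and $t$ have the same closed neighborhood in $D^0$, and we may replace $x$ by $t$. Hence (B3) holds.
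\end{proof}

\subsection{Proof of Theorem~\ref{thm:dec}}

For the rest of this section, the atom $G$ is $\Theta_3^r$-free, with $r$ fixed. The next lemma lets us treat an arbitrary tuple of vertices as if it were repeated many times. Its proof combines the minimax theorem with $\varepsilon$-nets, as in the domination arguments of~\cite{ABKKW,HLNT}.

\begin{lemma}\label{lem:limit}
Fix $t,m,N$, and give each tuple of at most $t$ vertices one of $m$ labels. There is a set $W\subseteq V(G)$ of bounded size such that every such tuple $T$ has a \emph{limit}. This is an array of length $N$, whose elements are the entries of $T$, such that
\begin{itemize}
\item every copy of $T$ has the same label and the same adjacencies as $T$;
\item if $x,x'\in T$ and $N[x]\cap W=N[x']\cap W$, then $x^i$ and $(x')^i$ have the same adjacency to $y^j$, for all $y\in T$ and $i\ne j$.
\end{itemize}
\end{lemma}
\begin{proof}
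We first show that the closed neighborhoods of $G$ have bounded VC-dimension. A large shattered set contains a large clique or a large stable set. In either case we obtain an array with elements $s,x,y$ such that $x^i\sim s^j$ exactly when $i=j$, $y^i\sim s^j$ exactly when $i\ne j$, and all copies of $x$ and $y$ form a clique. (In the stable case, choose these copies adjacent to two further fixed vertices of the stable set.) By Lemma~\ref{lem:array}(b), $s$ is sparse; flatten at $s$. Then $x$ is private and $y$ is far. With $b^\infty$ as in the last proof, $s\,x\,y\,b^\infty$ is a $C_4$. So the closed neighborhoods, and hence their pairwise symmetric differences, have bounded VC-dimension.

Fix a length, a label, and an adjacency pattern, and let $\mathcal T$ be the set of tuples having them. Fix an equivalence relation $E$ on the positions. Draw an arc from $T$ to $T'$ if some entry of $T$ lies in $N[x]\triangle N[x']$ for two $E$-equivalent entries $x,x'$ of $T'$. If some tuple has no loop, repeat it $N$ times. If there are many tuples with no arcs between them, apply Ramsey's theorem. In both cases we get an array with the required property for $E$-equivalent entries.

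Otherwise, every tuple has a loop, and the digraph has stability number less than a constant $N'$. By the Motzkin--Straus inequality~\cite{MS}, two independent samples from any distribution on $\mathcal T$ are equal or joined with probability at least $1/N'$. So some tuple sends arcs to a set of measure at least $1/(2N')$. By the minimax theorem, there is a distribution under which every tuple receives arcs from a set of measure at least $1/(2N')$. Choose a random entry of a random tuple. Every tuple then has $E$-equivalent entries $x,x'$ for which $N[x]\triangle N[x']$ has measure at least $1/(2N't^3)$. Theorem~\ref{thm:net} gives a bounded set meeting all such differences.

Let $W$ be the union of these sets over all $(\mathcal T,E)$ of the second kind. Given a tuple, let $E$ be the relation of having equal traces on $W$. The corresponding pair $(\mathcal T,E)$ cannot be of the second kind, so the tuple has a limit.
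\end{proof}

Apply Lemma~\ref{lem:limit} with one label and sufficiently large constants $t,N$, obtaining $W_0$. The sets of vertices with equal traces on $W_0$ are the \emph{coarse classes}, and the corresponding limits are \emph{coarse limits}.

Whenever we take a limit, we first add the following \emph{witnesses} to the tuple:
\begin{itemize}
\item paths through each connected set $D$ under discussion, joining the chosen vertices of $N[D]$;
\item two nonadjacent members of each class that is met and is not a clique;
\item an adjacent pair and a nonadjacent pair, where they exist, between any two classes that are met.
\end{itemize}
Elements from a class that is not a clique are then sparse, since otherwise two copies of the nonadjacent pair form a $C_4$. If two classes with dense elements are not complete (or not anticomplete), then neither are their elements, by Lemma~\ref{lem:array}(b).

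\begin{proof}[Proof of Theorem~\ref{thm:dec}]
We may assume that $G$ is not complete, so that it has a hole. Let $F_0$ be the union of the coarse classes that are not cliques. By Lemma~\ref{lem:bead}(b), applied in a limit, no induced $P_4$ has three consecutive vertices in $F_0$. We use the following consequence, valid when $D$ is $F_0$ or a bead:
\begin{equation}\label{eq:nest}
\text{if $x,d\in D$ are adjacent and $x$ does not dominate $d$, then $N[x]\cap D\subseteq N[d]$.}
\end{equation}

For a coarse class $P$ that is a clique, let $E(P)$ be the set of $d\in F_0$ with a neighbor $x\in P$ that does not dominate $d$. Suppose that $E(P)$ contains nonadjacent $d,d'$, with corresponding $x,x'$. Add these four vertices, and vertices showing the failure of domination, to the witnesses for $P$. Then elements from $P$ are dense in every limit. Indeed, otherwise $d,x,x',d'$ lie in one bead of a flat array, and (\ref{eq:nest}) gives first $d\sim x'$ and then $d\sim d'$.

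If instead $E(P)$ is a clique, let $E^+(P)$ be the set of $d\in F_0$ such that $N[e]\cap F_0\subseteq N[d]$ for some $e\in E(P)$. This is also a clique. Let $K$ be the union of $V(G)\setminus F_0$ and all the sets $E^+(P)$, and put $F=V(G)\setminus K$. By (\ref{eq:nest}), if $x\in K$ fails to dominate a neighbor in $F$, then $x\notin F_0$. So its class is of the first kind, and $x$ is dense in every limit.

Let $D$ be a component of $G[F]$; it satisfies (B3). If $N(D)$ were a clique, then $N[D]=V(G)$, and a hole would violate (B3). So $N(D)$ is not a clique. Let $U$ be the set of vertices of $N(D)$ adjacent to all other vertices of $N[D]$. Every other vertex of $N(D)$ fails to dominate some neighbor in $D$. Hence, in any limit flattened at the elements from $D$, it is dense, and is therefore private or outer.

It follows that $N(D)\setminus U$ consists of two anticomplete cliques. They can be named $A,B$ so that (B2) and (B4) hold, since a limit containing counterexamples for both namings would contradict Lemma~\ref{lem:bead}(b). Finally, (B5) follows from (B1)--(B4) by the proof of (4) in Lemma~\ref{lem:bead}.
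\end{proof}

Note that $K$ can be computed in polynomial time from $W_0$. From now on, a \emph{bead of $F$} is a component of $G[F]$. In a coarse limit flattened at such a bead, one side gives private elements and the other gives outer elements.

\subsection{How beads are attached}

A \emph{skew path} is an induced $P_4$ whose middle edge lies in $F$. By (B3), its ends lie on opposite sides of a bead. In a coarse limit, one end is private, and by Lemma~\ref{lem:bead}(c), every copy of the other end sees all other indices.

\begin{lemma}\label{lem:attach}
Let $D$ be a bead of $F$, with sides $A,B$.
\begin{enumerate}[(a)]
\item The coarse classes meeting one side of $D$ together form a clique, anticomplete to the coarse classes meeting the other side.
\item If $p$ lies on a side of $D$ and on a side of another bead $D'$ of $F$, and $o,o'$ lie on the respective opposite sides, then $o,o'$ are distinct and adjacent.
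\item No two skew paths with anticomplete middle edges have a common end.
\item Every hole containing an edge of $G[F]$ has length six.
\item There is no induced path $a\,z_0\dots z_m\,b$ with $a,z_0\in A$ and $z_m,b\in B$, whose other vertices lie outside $N[D]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in coarse limits, flattened at each of the relevant beads. Part (a) follows from Lemmas~\ref{lem:far} and~\ref{lem:bead}(b).

\claim{1}{Let $a\,g\,g'\,b$ be a skew path, and let $S\subseteq F$ be connected and anticomplete to $\{g,g'\}$. Then, in the limit, one of $a,b$ is anticomplete to all elements of $S$.}

Let $a$ be the private end, and suppose the contrary. With respect to the flattening at $S$, one of $a,b$ is private and the other is far. Let $w\in S$ be adjacent to the private one. If this is $a$, then $a\,w\,b^j\,g$ is a $C_4$ for some $j$. If it is $b$, then $a\,w^j\,b^j\,g$ is a $C_4$ for some $j$. This proves (1).

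\medskip
For (b), suppose first that $o=o'$. The vertices $p,o$ cannot have common neighbors in both beads, so they are the ends of a skew path, and (1) is violated. Suppose next that $o,o'$ are distinct and nonadjacent. Then $o\notin N(D')$ by (B1). Also, $o$ is not far for $D'$, because it is nonadjacent to both $p$ and $o'$, one of which is far for $D'$. The same holds for $o'$ and $D$.

Join $o$ to $p$ through $D$, and $p$ to $o'$ through $D'$. If $o$ is private for $D$, extend this path by another copy of $o$ nonadjacent to $o'$. Otherwise, extend it by a neighbor of $o$ in another copy of $D$. Do the same at $o'$, using a different index. This gives a $P_7$. (If both are private, then by symmetry $o^i\not\sim(o')^j$ for $i\le j$, and we use $o^{-1}$ and $(o')^1$.)

For (c), let the paths be $p\,g\,g'\,o$ and $p\,h\,h'\,o'$. By (1), $o$ is anticomplete to $h,h'$, and $o'$ to $g,g'$. If $o$ is the private end of its path, then $h'\,h\,p\,g\,g'\,o\,o^1$ is a $P_7$, and similarly for $o'$. Otherwise, $g'\,g\,p\,p^1\,h^1\,o'\,h^2$ is a $P_7$.

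For (d), the hole contains a skew path $a\,g\,g'\,b$; let $a$ be private. Suppose that the hole has exactly one further vertex $z$. Then $z\not\sim b^j$ for $j\ne0$, because of $z\,a\,g\,b^j$. So $z$ is sparse by Lemma~\ref{lem:array}(b). Next, $z\not\sim a^j$ for $j\ne0$, because of $z\,a^j\,g^j\,b$. Hence $z^1\,b^1\,b^2\,z^2\,a^2\,a^3\,z^3$ is a $P_7$. If the rest of the hole is $a\,z\,z'\,z''\,b$, then $z,z'$ are not far, being nonadjacent to $b$. So $g^1\,b\,g'\,g\,a\,z\,z'$ is a $P_7$.

For (e), clearly $m\in\{2,3\}$. If $m=2$, then $z_0\,z_1\,z_2$ and a path through $D$ form a $C_4$ or violate (d). Let $m=3$, and by symmetry let $a$ be private, with a neighbor $v\in D$. The elements $z_1,z_2$ are not far, being nonadjacent to $b$. Let $b$ see distinct $j,l$. Then $z_3$ sees $j$, or $v^j$ extends the path to a $P_7$. So $z_2\not\sim a^j$, because of $a^j\,v^j\,z_3\,z_2$. If $z_1\not\sim a^j$, then $z_2\,z_1\,z_0\,a^j\,v^j\,b\,v^l$ is a $P_7$. Otherwise, follow $z_2\,z_1\,a^j\,a$ by a path through $D$ to $b$, and then by $v^l$. This also gives a $P_7$.
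\end{proof}

Partition $K$ into at most $\theta$ cliques. We shall apply Lemma~\ref{lem:limit} a second time, with $t,N$ large in terms of $\theta$. The labels will record at least the coarse class of each entry, and the clique of $K$ containing it, if any. Let $W_1$ be the resulting set, and call the corresponding limits \emph{fine}. Two vertices of $K$ are in the same \emph{fine class} if they have the same coarse class, the same clique, and the same trace on $W_1$. In a fine limit, all elements from $K$ are dense.

\begin{lemma}\label{lem:fine}
In a fine limit, let $p,o,q$ be elements from $K$, and suppose that some copies of $p$ and $o$ lie on opposite sides of a bead $D$ of $F$.
\begin{enumerate}[(a)]
\item The element $q$ is not mixed with both $p$ and $o$.
\item If $q$ is complete to neither $p$ nor $o$, then no copy of $q$ has a neighbor in $D$.
\item If $q$ is mixed with $p$ and not complete to $o$, then all copies of all elements from the fine class of $p$ are complete to $D$.
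\end{enumerate}
\end{lemma}
\begin{proof}
We pick boundedly many vertices out of the fine limit, and take a coarse limit of them, flattened at $D$. Superscripts refer to the coarse limit, and $p,o$ denote the given copies.

(a) Suppose otherwise. Pick two copies $q,q'$ of $q$. For each of $p$ and $o$, pick a copy adjacent to exactly one of $q,q'$, and a copy adjacent to neither. If $q$ is sparse in the coarse limit, flatten at $\{q,q'\}$. One of the two distinguishing vertices is private, and the elements from the coarse class of the other are outer. This contradicts Lemma~\ref{lem:bead}(c).

So $q$ is dense, and mixed with $p$ and $o$. Let $p$ be private for $D$, with a neighbor $v\in D$, and let copies of $o$ see smaller indices. By Lemma~\ref{lem:far}, $q$ is not far. Hence $q^0$ cannot be adjacent to both $p^l$ and $o^m$ when $l\ne0$ and $o^m$ sees $l$. It follows that $p\to q\to o$, and that copies of $o$ see no larger indices. Then $p^1\,p^3\,q^2\,q^5\,o^4\,o^7\,v^6$ is a $P_7$.

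(b) By Lemma~\ref{lem:attach}(a), such a copy lies on neither side of $D$. So it is adjacent to both $p$ and $o$, contrary to (a).

(c) By (a), $q$ is anticomplete to $o$. Suppose that one of the copies in question, say $s$, has a nonneighbor $u\in D$. Pick copies $q,q'$ of $q$ such that $q$ is adjacent to both $p$ and $s$, and $q'$ to neither. By (b), they are anticomplete to $D\cup\{o\}$. In the coarse limit, $q'$ is adjacent to neither $p$ nor $o$, so $q,q'$ are not far for $D$. Let $v\in D$ be adjacent to $p$.

\emph{Suppose that $p$ is private}, and let copies of $o$ see smaller indices. Then $q\sim p^{-1}$, since otherwise $q'\,q\,p\,p^{-1}\,v^{-1}\,o\,v^{-2}$ is a $P_7$. If $q$ is dense, then $q\to p$, and $q^{-2}\not\sim o$ because of $q^{-2}\,p^{-3}\,v^{-3}\,o$. Following $q^{-2}\,q'\,p^{-1}\,p$ by a path through $D$ to $o$, and then by $v^{-4}$, gives a $P_7$.

So $q$ is sparse; flatten at $\{q,q'\}$ as well. For this flattening, $p$ is outer, and so $o$ is not far. We have $q\sim p^1$, since otherwise $q'\,q\,p\,p^1\,v^1\,o^3\,v^2$ is a $P_7$. By Lemma~\ref{lem:bead}(d), $q'$ has a private neighbor $e$, which is anticomplete to $p$. For $i\ne j$ we have $e^i\not\sim v^j$, because of $v^j\,p^j\,(q')^i\,e^i$. Now $(q')^1\,p\,p^1\,q'\,e\,o^4\,v^2$ is a $P_7$ if $e\sim o^4$, and $v^2\,o^4\,v^1\,p^1\,q'\,e\,e^3$ is one otherwise.

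\emph{Suppose that $p$ is outer}; then so is $s$, and $o$ is private. It suffices to find a private neighbor $e$ of $u$, and an index $j$ seen by $s$, such that $e^0,e^j$ are nonadjacent to $q,q'$. For then $q'\,q\,s\,u^j\,e^j\,e\,u$ is a $P_7$. For every such $e$ and $j$ we have $q\not\sim e^j$, because of $q\,s\,u^j\,e^j$. If $u\sim o$, take $e=o$; here $q'\not\sim o^j$ because $q,q'$ are in one coarse class.

Otherwise, $s$ sees all other indices by Lemma~\ref{lem:bead}(c), and $e$ exists by Lemma~\ref{lem:bead}(d). If $q$ is dense, it is anticomplete to $e$, and we replace $q'$ by a copy $q^i$ nonadjacent to $s$, with $i\ne 0,j$. If $q$ is sparse, flatten at $\{q,q'\}$. Then $e$ is not far for this flattening. If $e^0$ were adjacent to $q$ or $q'$, then $s$ would be outer for it. That neighbor of $e^0$, together with $e^0$, $u$, and a suitable copy of $s$, would form a $C_4$.
\end{proof}

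\section{The coloring algorithm}\label{sec:col}

The algorithm has the following outline.

\begin{framed}
\noindent 1. Reduce to atoms with no large $\Theta_3^r$.\\[2pt]
2. Replace the beads by counting constraints on a coloring of $K$.\\[2pt]
3. Guess how many colors meet each set of fine classes, and solve a matching problem.\\[2pt]
4. Turn the matching into a coloring by exchanges.
\end{framed}

The final coloring can be checked. We therefore only have to analyze the algorithm when $G$ is $k$-colorable and all guesses are right. We assume that $k\le|V(G)|$.

\subsection{Removing large thetas}\label{sec:theta}

Let $A,B$ be nonempty anticomplete cliques, and let $U^*$ be the clique of all vertices complete to $A\cup B$. An \emph{$(A,B)$-rung} is a component $D$ of $G\setminus(A\cup B\cup U^*)$ with the following properties. It is a clique, no vertex of $U^*$ is mixed on it, and it has a partition into nonempty sets $L,R$ such that $L$ is complete to $A$ and anticomplete to $B$, and $R$ is complete to $B$. The rung is \emph{plain} if $R$ is anticomplete to $A$.

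By $C_4$-freeness, the sets $N(R)\cap A$ of different rungs are disjoint, and a rung that is not plain is complete to $U^*$. Also, $(A,B)$ and $(B,A)$ cannot both have rungs that are not plain. So we regard the pair as unordered, and name its members so that all its rungs are $(A,B)$-rungs.

\begin{lemma}\label{lem:rung}
Let $G$ be an atom, and let $Z\subseteq V(G)$ have bounded stability number. If two nonadjacent vertices $x,y$ both have neighbors in many components $D^i$ of $G\setminus Z$, then many of these components are rungs of a single pair.
\end{lemma}
\begin{proof}
After discarding at most three components, none contains a common neighbor of $x,y$, or the last three vertices of an induced $P_4$ starting at $x$ or $y$. Put $L^i=N(x)\cap D^i$ and $R^i=N(y)\cap D^i$, and take a path $x\,v^i\,w^i\,y$ through $D^i$. A vertex $d\in D^1\setminus(L^1\cup R^1)$ would have a neighbor $v\in L^1$, and $d\,v\,x\,v^2\,w^2\,y\,w^3$ would be a $P_7$. So $D^i=L^i\cup R^i$. No vertex of one part is mixed on a component of the other, and its neighbors in the other part form a clique. Hence $D^i$ is a clique.

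A common neighbor of $x,y$ is not mixed on any $D^i$, by $C_4$-freeness. Let $U^i$ be the set of common neighbors of $x,y$ in $N(D^i)$. Put $A^i=N(D^i)\setminus N[y]$ and $B^i=N(D^i)\setminus N[x]$.

\claim{1}{For all but boundedly many $i$, the set $A^i$ is complete to every $L^j$.}

Otherwise, form a flat array with a counterexample $z^i\in A^i$. Suppose that $z$ is private. If it has no neighbor in $R^0$, we may take $z\sim v$, and $z^2\,z^1\,v^1\,w^1\,y\,w^3\,v^3$ is a $P_7$. Otherwise, take $z\sim w$. The path $z^2\,z^1\,w^1\,y\,w^3\,v^3$ extends by $x$ if $z\not\sim x$. If $z\sim x$, then $z\sim v$, and the path extends by $v^2$.

So $z$ is far, and one of its copies, which we call $z$, has neighbors in many components. It has neighbors in at most one $R^j$. So it has neighbors in many $L^j$, and is equal or adjacent to $x$. Suppose that $z$ has a nonneighbor $v^j\in L^j$. Then $z\not\sim w^j$. For suitable $l,m$ and neighbors $v^l\in L^l$, $v^m\in L^m$ of $z$, the path $v^m\,z\,v^l\,w^l\,y\,w^j\,v^j$ is a $P_7$. This proves (1).

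\medskip
By (1) and symmetry, we may assume that $A^i=A$ and $B^i=B$ for all $i$, with $A$ complete to all $L^i$ and $B$ complete to all $R^i$. These sets are cliques. A vertex of $A$ has neighbors in at most one $R^i$, and a vertex of $B$ in at most one $L^i$. So $A$ is anticomplete to $B$. Edges from $A$ to $R^i$ and from $B$ to $L^j$, with $i\ne j$, would give a $C_4$. After discarding one component and using symmetry, $B$ is therefore anticomplete to all $L^i$.

It remains to see that $U^i$ is complete to $A\cup B$ for all but boundedly many $i$. Otherwise, form an array with $u^i\in U^i$ nonadjacent to, say, $z^i\in A$. Then $u$ is private, as $u^i,z^i$ cannot have two nonadjacent common neighbors. Also $z^1\not\sim u^2$, because of $z^1\,u^2\,u^1\,v^1$. So $w^2\,u^2\,u^1\,v^1\,z^1\,v^3\,w^3$ is a $P_7$.
\end{proof}

\begin{lemma}\label{lem:theta}
There is a constant $r$ with the following property. Given an atom $G$ and an integer $k$, one can compute in polynomial time a list of $(P_7,C_4,\Theta_3^r)$-free graphs. If $G$ is $k$-colorable, then some graph on the list is $k$-colorable, and any of its $k$-colorings yields a $k$-coloring of $G$ in polynomial time.
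\end{lemma}
\begin{proof}
A pair with at least two rungs is determined by any induced path $x\,v\,w\,y$ through one of its rungs. Indeed, $A\cup B$ consists of the vertices of $N[v]\cup N[w]$ that have a neighbor outside this set and are not common neighbors of $x,y$. Call a pair \emph{big} if it has at least $30$ rungs. All big pairs can thus be found in polynomial time.

\claim{1}{The number of big pairs is bounded.}

Suppose not. For each big pair, choose $x\in A$, $y\in B$, and induced paths $x\,v\,w\,y$ through $29$ rungs, and form an array. Each set $A\cup B\cup U^*$ has stability number two. So, by Ramsey's theorem, we may discard four of the rungs so that the remaining ones avoid these sets for all indices. They are then pairwise anticomplete, and their elements are sparse. Two of the remaining paths, $x\,v\,w\,y$ and $x\,v'\,w'\,y$, agree in the adjacency of $y^{\pm1}$ to the second vertex and of $x^{\pm1}$ to the third.

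Flatten at $\{v,w\}$. The array is tame, since otherwise Lemma~\ref{lem:rung} shows that two of the big pairs coincide. So one of $x,y$ is outer, and the other is private. If $y$ is outer, then $x\,v\,y^j\,v'$ is a $C_4$ for some $j$, and similarly if $x$ is outer. This proves (1).

\medskip
Call a rung of a big pair \emph{clean} if it avoids the sets $A\cup B\cup U^*$ of all big pairs. All but boundedly many such rungs are clean, and clean rungs are pairwise anticomplete. For each big pair with at least eight clean rungs, guess the number $p$ of colors that appear on both $A$ and $B$ in some fixed $k$-coloring.

Consider a clean rung $L\cup R$ of this pair, and let $U$ be its neighborhood in $U^*$. Write $R=\{w_1,w_2,\dots\}$ so that the sets $A_j=N(w_j)\cap A$ decrease. Given a coloring of the rest of the graph, let $p_j$ be the number of colors on both $A_j$ and $B$. By Hall's theorem, since $|L|+|A|+|U|\le k$, the coloring extends to the rung exactly when
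\[
 j+|U|+|A_j|-p_j+\max\{|B|,\ |L|+p\}\le k\qquad\text{for all }j.
\]
We delete $L$, and add $\max\{0,|L|+p-|B|\}$ true twins of $w_1$. The condition for extending to the new clique is the displayed one, with the guessed value of $p$.

We also add one plain rung, with parts of sizes $k-|A|-|U|$ and $|A|-p$. It can be colored in the fixed coloring, and it forces at most $p$ colors to appear on both $A$ and $B$. Its set $U$ is chosen as follows. If some clean rung is plain, the new rung replaces it and keeps its set $U$; the conditions of the replaced rung involve only $p$. Otherwise, $U=U^*$. The displayed conditions only get weaker when $p$ decreases, so the resulting graph $G'$ has the required coloring property.

Deleting vertices and adding true twins preserves $(P_7,C_4)$-freeness. Suppose that a $P_7$ or $C_4$ uses a new rung of the second kind. Some original clean rung of the same pair avoids this subgraph, as does its set $N(R)\cap A$. Using that rung instead gives a $P_7$ or $C_4$ in $G$.

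Finally, a large $\Theta_3^r$ in $G'$ gives a large one in $G$ that avoids all deleted sets $L$. Flatten at its middle edges. By Lemma~\ref{lem:rung}, many of them lie in clean rungs of one big pair. Each of these edges meets the corresponding set $L$, a contradiction.
\end{proof}

From now on, $G$ is a $k$-colorable $\Theta_3^r$-free atom, with $K$ and $F$ as in Section~\ref{sec:dec}.

\subsection{Coloring the beads}

A $k$-coloring of $G[K]$ is \emph{good} if, for every nonempty clique $C\subseteq F$, at least $|C|$ colors are absent from the common neighbors of $C$ in $K$. Every $k$-coloring of $G$ restricts to a good coloring.

For a bead $D$ with sets $A,B,U$, let $X$ be the set of its vertices that are not complete to $B$. Adjacent vertices of $X$ have a common nonneighbor in $B$. By (B4) and (B5), they have the same nonempty neighborhood in $A$. Moreover, $N[x]\cap D$ is a clique for every $x\in X$. Indeed, by (B3), two nonadjacent neighbors of $x$ in $D$ would both lie in $X$, contrary to (B2).

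\begin{lemma}\label{lem:extend}
Given a good coloring, one can find a $k$-coloring of $G$ in polynomial time.
\end{lemma}
\begin{proof}
Call the two ends of a skew path a \emph{bad pair}. We either extend the coloring, or find a good coloring with fewer monochromatic bad pairs. For $v\in F$, let $\Lambda(v)$ be the set of colors absent from $N(v)\cap K$, and let $\Lambda(C)=\bigcup_{v\in C}\Lambda(v)$.

A non-nested edge of a bead $D$ is the middle edge of a skew path $a\,g\,g'\,b$, with $a\in A$ and $g\in X$. By (B3), $g$ and $g'$ have the same closed neighborhood $Q$ in $D$, and $Q$ is a clique. If $w\in Q$ and both $wg,wg'$ are nested, then $w$ dominates $g$ and $g'$. For otherwise it is dominated by both, and the edge $gw$ violates (B4).

Color the vertices of $F$ that lie on no non-nested edge of $G[F]$ greedily, in order of decreasing degree. The previously colored neighbors of a vertex dominate it, so goodness provides a color. The uncolored vertices lie in the cliques $Q$, and are dominated by the colored vertices of their clique. So we can finish if $|\Lambda(C)|\ge|C|$ for all subsets $C$ of all the cliques $Q$.

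Suppose that this fails in some $Q\subseteq D$. Call a subset of $Q$ \emph{closed} if it contains every vertex of $Q$ that dominates one of its members. Let $C$ be a minimal closed set with $|\Lambda(C)|<|C|$. Both $Q\cap X$ and $Q\setminus X$ are chains under domination, so there are only polynomially many closed sets. By goodness, some color, say $1$, is absent from the common neighbors of $C$ but does not belong to $\Lambda(C)$. Hence the least vertices $g\in X$ and $g'\notin X$ of the two chains in $C$ lie on a skew path $a\,g\,g'\,b$ whose ends have color $1$.

Call a clique \emph{tight} if it attains equality in the definition of goodness.

\claim{1}{Some color in $\Lambda(g)\cap\Lambda(g')$ appears on a common neighbor of every tight clique of $D$ that is complete to $\{a,b\}$.}

Such a clique $C'$ lies in $Q$, and is closed because it is tight. Each of its vertices dominates $g$ or $g'$, so $C'\subseteq C\setminus\{g,g'\}$. By minimality, $|\Lambda(C')|=|C'|$, and $\Lambda(C')$ is exactly the set of colors absent from its common neighbors. By submodularity, the union $C^*$ of these cliques also satisfies $|\Lambda(C^*)|=|C^*|$.

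Let $C_1,C_2$ be the smallest closed sets containing $C^*\cup\{g\}$ and $C^*\cup\{g'\}$. They are proper subsets of $C$, with union $C$. If $\Lambda(g)\cap\Lambda(g')\subseteq\Lambda(C^*)$, then
\[
|\Lambda(C)|=|\Lambda(C_1)|+|\Lambda(C_2)|-|C^*|\ge|C|,
\]
a contradiction. This proves (1).

\medskip
Let this color be $2$; it is absent from $B\cup U$. Let $J$ be the subgraph induced by the vertices of $K$ of colors $1$ and $2$, and the vertices of $F\setminus D$ adjacent to neither $a$ nor $b$. An induced path from $a$ to $b$ in $J$ would form a hole with $g,g'$. By Lemma~\ref{lem:attach}(d), it would have two interior vertices, and both would have color $2$. So no such path exists. Exchange colors $1$ and $2$ on the component of $J$ containing $a$.

The new coloring is good for the cliques of $D$, by (1). Let $C'$ be a clique in another bead $D'$. If $C'$ meets $J$, then its common neighbors of colors $1,2$ lie in one component of $J$. Otherwise, since $N(D')$ does not contain both $a$ and $b$, one of them is complete to $C'$. By Lemma~\ref{lem:attach}(b), it was the only vertex of color $1$ in $N(D')$. In both cases, the number of colors on the common neighbors of $C'$ does not increase.

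The pair $\{a,b\}$ is no longer monochromatic. Suppose that another bad pair has become monochromatic. If its middle edge lies in $D'\ne D$, then this edge is not contained in $J$. So $a$ or $b$ lies in $N(D')$, and belongs to the pair by Lemma~\ref{lem:attach}(b). This contradicts Lemma~\ref{lem:attach}(c). Otherwise, the pair comes from a skew path $a'\,h\,h'\,b$ through $D$, where $a'$ had color $2$. By Lemma~\ref{lem:attach}(c), $h\in Q$. As $g,h\in X$, we get $a'\sim g$, contrary to $2\in\Lambda(g)$.
\end{proof}

We next rewrite goodness in a form suited to matching. A \emph{rectangle} of a bead is a set $A'\times B'$, where each of $A'\subseteq A$ and $B'\subseteq B$ is the set of common neighbors, on that side, of some subset of the bead. A \emph{pairing} is a set of disjoint pairs in $A\times B$. It \emph{fills} a list of rectangles if the members of the list can be assigned distinct pairs contained in them.

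\begin{lemma}\label{lem:slots}
For each bead of $F$, one can compute in polynomial time a list of rectangles with the following properties.
\begin{enumerate}[(a)]
\item A $k$-coloring of $G[K]$ is good if, for every bead, the monochromatic pairs in $A\times B$ fill its list.
\item For every good coloring, the list is filled by a pairing on the same vertices as the monochromatic pairs in $A\times B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a clique $C$ of the bead, let $A(C),B(C)$ be its sets of common neighbors in $A,B$. Goodness requires at least $|C|+|U|+|A(C)|+|B(C)|-k$ monochromatic pairs in $A(C)\times B(C)$. Call this number the \emph{demand}. Each such rectangle is determined by two vertices of $C$, and if it is nonempty, then by (B2) the vertices complete to it form a clique. So we can list the rectangles of positive demand, with their largest demands.

By (B2), the sets $A(C)$ form a laminar family, and the sets $A(x)$ for $x\in X$ are equal or disjoint. A rectangle not contained in any $A(x)\times B$ has $B(C)=B$. The rectangles inside one $A(x)\times B$ come from subsets of the clique $N[x]\cap D$. So their first factors form a chain, and so do their second factors. Order these rectangles by decreasing demand, and replace each by its intersection with all earlier ones, keeping its demand. The new system of demands is laminar, and implies the old one.

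Conversely, take a pairing that meets the old demands. Re-pair its vertices inside each $A(x)\times B$ in the order of the two chains. No rectangle loses pairs. The number of pairs in an intersection of these rectangles is now the minimum of their numbers of pairs. So the new demands are met.

Finally, process the laminar family from small to large. List each rectangle as often as is needed to bring the number of listed rectangles inside it up to its demand. A pairing fills this list exactly when it meets the new demands, by assigning pairs greedily from small to large.
\end{proof}

We call the members of the list the \emph{slots} of the bead, and write $A_s\times B_s$ for a slot $s$. We add $|A|$ \emph{optional} slots equal to $A\times B$.

\subsection{The matching problem}

From now on, \emph{class} means fine class. By Lemma~\ref{lem:array}(d), applied in fine limits, the classes mixed with a class $P$ fall into groups, which are complete within a group and anticomplete between groups. These groups are the \emph{ports} of $P$.

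A class meeting a side of a bead is \emph{rigid} for the bead if it is complete to it, and \emph{loose} otherwise. Lemma~\ref{lem:fine}(c) gives the following.
\begin{equation}\label{eq:loose}
\parbox{0.85\textwidth}{If $P$ is loose for a bead, then every class mixed with $P$ is complete to every class meeting the opposite side.}
\end{equation}
In particular, a loose class has at most one port, since two ports would give a $C_4$ in a limit. The \emph{signature} of a bead records which classes meet each side, and which of them are rigid.

A \emph{type} is a set of classes, no two of them complete, together with a set of marks. A \emph{mark} is a triple $(\Sigma,P,Q)$, where $\Sigma$ is a signature, and $P,Q$ are classes of the type that meet the sides $A,B$ respectively according to $\Sigma$. A \emph{plan} gives each of the $k$ colors a type, so that each class $P$ occurs in exactly $|P|$ types, and no two marks of one type share a class. There are boundedly many types, and hence polynomially many plans up to renaming colors.

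A color \emph{uses} a port of $P$ if its type contains $P$ and a class of that port; this class is then unique. The color is \emph{double at $P$} if it uses two ports of $P$. A \emph{realization} of a plan consists of choices as in (R1) and (R2), subject to (R3) and (R4).
\begin{enumerate}[(R1)]
\item For each color and each mixed pair of classes in its type, we choose two nonadjacent vertices, one from each class.
\item For each mark $(\Sigma,P,Q)$ of each color, we choose a \emph{first slot} $s$ and a \emph{second slot} $s'$, both from beads of signature $\Sigma$. If $P$ is loose, we choose a vertex of $P\cap A_s$; if $Q$ is loose, we choose a vertex of $Q\cap B_{s'}$. Each slot occurs once as a first slot and once as a second slot, except that an optional slot may not occur at all.
\item If $P$ has at most one port, then all vertices chosen from $P$ are distinct. Otherwise, the vertices chosen from $P$ for any one port are distinct.
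\item If $P$ has exactly two ports, then the number of its vertices chosen for both ports equals the number of colors double at $P$.
\end{enumerate}
Thus a color may use different vertices of $P$ at different ports, and different slots at the two ends of a mark.

A good coloring defines a plan. The type of a color consists of the classes it meets, with one mark for each of its pairs on opposite sides of a bead. These marks share no class, by Lemma~\ref{lem:attach}(b). This plan has a realization: use the vertices of the coloring, and take the slots from Lemma~\ref{lem:slots}(b), with optional slots for the remaining pairs. Condition (R3) follows from (\ref{eq:loose}).

\begin{lemma}\label{lem:match}
If a plan has a realization, then one can be found in randomized polynomial time.
\end{lemma}
\begin{proof}
We build a labeled graph. A vertex $p$ of a class $P$ has one node for each port of $P$, or a single node if $P$ has none. If $P,Q$ are mixed, then for nonadjacent $p\in P$ and $q\in Q$, we join the appropriate nodes by an edge labeled $\{P,Q\}$.

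A slot $s$ of signature $\Sigma$ has two nodes $s_A,s_B$. Join $s_A$ to the node of each vertex of $A_s$ that lies in a loose class $P$, with label $(\Sigma,A,P)$. Also join it to a new pendant node, with label $(\Sigma,A,\text{rigid})$. Treat $s_B$ likewise. The plan prescribes the number of edges of each label so far. If $s$ is optional, add the edge $s_As_B$, labeled $\Sigma$. Prescribe for this label the number of slots of signature $\Sigma$ minus the number of marks of signature $\Sigma$. The counts then force all nodes $s_A,s_B$ to be covered.

Finally, let $P$ have two ports, used by $n_1$ and $n_2$ colors, of which $n_{12}$ are double. For $p\in P$ with nodes $p_1,p_2$, add a node $p_0$ and the edges $p_1p_2$, $p_0p_1$, $p_0p_2$. Give these three labels depending on $P$, with counts $|P|-n_1-n_2+n_{12}$, $n_2-n_{12}$, and $n_1-n_{12}$, respectively. These counts force all nodes $p_1,p_2$ to be covered, and exactly $n_{12}$ of the triangles to be unused. This is (R4).

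Matchings with the prescribed counts correspond to realizations, by distributing their edges among the colors according to labels. Apply Theorem~\ref{thm:MVV}.
\end{proof}

\subsection{From a realization to a coloring}

A \emph{whirl} in an array consists of four dense elements $x_0\to x_1\to x_2\to x_3\to x_0$. Two elements are \emph{equivalent} if they have the same adjacency to every element at different indices.

\begin{lemma}\label{lem:whirl}
Suppose that a long array in an atom $G$ has a whirl $x_0,\dots,x_3$. Then $\alpha(G)$ is bounded by an absolute constant, and $\{x_0^0,\dots,x_3^0\}$ is not stable. A dense element mixed with $x_i$ is equivalent to $x_{i-1}$ or $x_{i+1}$. Any other dense element is complete to all of $x_0,\dots,x_3$, or to exactly two consecutive ones.
\end{lemma}
\begin{proof}
If $\{x_0^0,\dots,x_3^0\}$ were stable, then $x_0^1\,x_0^2\,x_1^1\,x_1^2\,x_2^1\,x_2^2\,x_3^1$ would be a $P_7$.

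Let $H$ consist of a large constant number of copies of the whirl. Say that a vertex $u$ has \emph{pattern} $I\subseteq\mathbb Z_4$ on a set of $20$ indices if, at each of them, it is adjacent exactly to the $x_i$ with $i\in I$. Any two vertices have patterns on a common set of indices. A pattern with two opposite members is $\mathbb Z_4$, by $C_4$-freeness. The induced path
\[
x_0^4\,x_1^1\,x_1^5\,x_2^2\,x_2^6\,x_3^3
\]
shows that no pattern has size one. It also shows that if $u$ is adjacent to exactly two consecutive $x_i$ on six indices, then every neighbor of $u$ has a neighbor in those copies.

Consequently, a vertex with an empty pattern is anticomplete to $H$. Suppose that such vertices exist, and let $C$ be a component of the graph they induce. Two nonadjacent vertices of $N(C)$ must both have pattern $\mathbb Z_4$ on common indices, which gives a $C_4$. So every pattern is $\mathbb Z_4$ or consists of two consecutive members. In particular, every vertex has two nonadjacent neighbors in $H$, and $G$ is a union of at most $|H|^2$ cliques.

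Let $u$ be dense and mixed with $x_1$; by symmetry, $u\to x_1$. Then $u$ is anticomplete to $x_2$, so $u^0$ has pattern $\{0,1\}$ on smaller indices. By Lemma~\ref{lem:array}(d), $u$ is complete to $x_0$, so $u^0$ has pattern $\{3,0\}$ on larger indices. Thus $u,x_1,x_2,x_3$ is a whirl. A pattern is determined by its intersection with $\{1,2,3\}$, so $u$ is equivalent to $x_0$.
\end{proof}

A \emph{virtual hole} is a cyclic sequence of at least four elements, in which two elements are anticomplete exactly when they are not consecutive. Along any proper segment of it, we can choose copies forming a path, starting from any copy of the first element. Where two consecutive elements are complete, the choices on the two sides can be shifted independently.

\begin{lemma}\label{lem:virtual}
In a fine limit, let $p,q,z_1,\dots,z_s,r$ be a virtual hole. Suppose that $p,q,r$ are from $K$, that $q,r$ are mixed with $p$, and that $p$ lies in no whirl. Then $s=2$, and every element from $K$ that is mixed with $p$ is complete to $q$ or to $r$. Those complete to $q$ are complete to $z_1$ and anticomplete to $z_2$, and symmetrically for $r$.
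\end{lemma}
\begin{proof}
\mbox{}
\claim{1}{In every such virtual hole, $s=2$ and some two consecutive elements are complete.}

Suppose first that all consecutive pairs are mixed. If some element is from $F$, let $z$ be the first such element after $q$. Let $w,x$ be its two predecessors, in this order, and let $y$ be the next element from $K$. Copies of the segment from $x$ to $y$ form a path through a bead. Since $w$ is mixed with $x$ and not complete to $y$, Lemma~\ref{lem:fine}(c) makes every copy of $x$ complete to that bead. But $x$ is mixed with $z$.

So all elements are dense, and each consecutive pair carries an arrow. If $s=1$, the arrows do not form a directed cycle, and suitable copies form a $C_4$. If $s=2$, there are consecutive elements $x\to y\to z$, followed by some $u$. Then $x^1\,x^3\,y^2\,y^5\,z^4$ extends to a $P_7$ by two copies of $u$. If $s\ge3$, we get a $P_7$ from two copies of $p$, copies of $q,z_1,z_2$, and two copies of $z_3$.

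Thus some consecutive pair is complete. If $s=1$, we get a $C_4$. If $s\ge3$, two copies of $p$ and copies of $q,z_1,z_2,z_3$ form an induced path. It extends by $z_4$ if $s\ge4$. If $s=3$, we shift at the complete pair so that it extends by a copy of $r$ nonadjacent to both copies of $p$. This proves (1).

\medskip
Let $q_1$ be from $K$, mixed with $p$, and complete to $q$; possibly $q_1=q$. It is anticomplete to $r$ by Lemma~\ref{lem:array}(d), and hence to $z_2$ by (1). Suppose that it is not complete to $z_1$. If it is mixed with $z_1$, replace $q$ by $q_1$. Using a complete pair, choose an induced path on copies of $p,r,z_2,z_1,q$, with the copy of $q$ far from that of $p$ on the nonadjacent side. Add a copy of $p$ nonadjacent to that of $r$, and a copy of $q_1$ nonadjacent to that of $z_1$ and close to that of $q$. This gives a $P_7$. So $q_1$ is complete to $z_1$, and symmetrically for $r$.

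Finally, let $u$ be from $K$, mixed with $p$, and anticomplete to $q,r$. By (1), it is anticomplete to $z_1,z_2$. Two copies of $u$, followed by copies of $p,q,z_1,z_2,r$ with the last one nonadjacent to that of $p$, form a $P_7$.
\end{proof}

We now specify the plan to be used. Among all good colorings, let $\varphi$ minimize
\[
\Phi=\sum|N(x)\cap N(y)|,
\]
where the sum is over the monochromatic pairs $\{x,y\}$ whose coarse classes are mixed. In the second application of Lemma~\ref{lem:limit}, we let the label of a tuple also record which entries have the same color under $\varphi$.

Fix a constant $t_1$, depending only on $\theta$, that exceeds the size of the tuples in the proof of (2) in Lemma~\ref{lem:round} below. We take $t$ much larger than $t_1$. A class $P$ is \emph{round} if some tuple of at most $t_1$ vertices has, in every fine limit, a whirl containing an element from $P$.

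If a round class exists, then $\alpha(G)$ is bounded by an absolute constant, and we may assume that coarse limits are longer than this. All their elements are then dense. So $F=\emptyset$, and coarse classes have ports just as fine classes do. By Lemma~\ref{lem:whirl}, a round class has at most two ports.

\begin{lemma}\label{lem:extremal}
Let $P$ be a round class at which some color of $\varphi$ is double. Then no color is double at a class mixed with $P$. If a color uses a port $\sigma$ of $P$, then its type has at most one class outside $\{P\}\cup\sigma$, and that class is anticomplete to all classes of $\sigma$.
\end{lemma}
\begin{proof}
Let $S'$ be a color class double at $P$. Let $S$ be a color class containing a vertex $q$ from a class mixed with $P$. Take a fine limit of $S$, $S'$, the tuple that makes $P$ round, and a vertex from any chosen class of the port containing the class of $q$. It has a whirl $x_0,\dots,x_3$ with $x_2$ from $P$. After reversing the order if necessary, $q$ is equivalent to $x_1$, and $S'$ contains elements $q',p',r$ equivalent to $x_1,x_2,x_3$.

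\claim{1}{$S$ does not contain elements $z,p$ equivalent to $x_0,x_2$.}

Suppose that it does. Each copy of $\{z,q,p\}$ is monochromatic. If the color classes of many copies had a fourth vertex, we could add it as an element. It would be complete to none of $z,q,p$, so it would be equivalent to $x_3$, and we would have a stable whirl. This contradicts Lemma~\ref{lem:whirl}. We may therefore assume that $\{z^1,q^1,p^1\}$ and $\{(q')^2,(p')^2,r^2\}$ are entire color classes. Exchanging the colors of $z^1$ and $r^2$ gives another $k$-coloring of $G$. We show that $\Phi$ decreases.

The coarse classes of opposite elements of a whirl are mixed with a common class and are not complete. So they are anticomplete, and these pairs do not contribute to $\Phi$. By symmetry, it suffices to show that
\[
N(z^1)\cap N((q')^2)\subsetneq N(z^1)\cap N(q^1).
\]
The vertex $\tilde z=z^{3/2}$ lies in the second set only. Suppose that $u$ lies in the first set only. Then $u\not\sim\tilde z$, because of $u\,\tilde z\,q^1\,(q')^2$. So the coarse classes of $u$, $q$, and $q'$ are all mixed with that of $z$. Since $u\sim(q')^2\sim q^1$, they lie in one port. Hence $u\sim q^1$, a contradiction. This proves (1).

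\medskip
If $S$ were double at the class of $q$, it would violate (1). Now let $S$ use a port of $P$ through $q$, and let $w\in S$ lie outside $P\cup\{q\}$. By Lemma~\ref{lem:whirl} and (1), either $w$ is equivalent to $x_3$, or it is complete to $x_3,x_0$ and anticomplete to $x_1,x_2$. Any two such elements are complete, so there is at most one. It is anticomplete to every element equivalent to $x_1$, as required.
\end{proof}

\begin{lemma}\label{lem:round}
Given any realization of the plan of $\varphi$, and the set of round classes, one can find a good coloring in polynomial time.
\end{lemma}
\begin{proof}
To \emph{exchange} a set of classes between two colors is to move each occurrence of these classes from its type to the other type, together with its chosen vertices and its marks. We shall exchange only sets that are anticomplete to the other classes of the two types, apart from the class being processed. So no type acquires two complete classes, and the choices in (R1) remain valid.

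For a mark, a \emph{link} is a path through a bead of its signature, with ends in its two classes. By Lemma~\ref{lem:fine}(b), in a fine limit the interior elements of a link are anticomplete to the elements from all other classes of the same type.

\medskip\noindent\textbf{Step 1: slots.}
Let two colors have marks $(\Sigma,P_1,Q_1)$ and $(\Sigma,P_2,Q_2)$. Form a graph $\Gamma$ on the classes of the two types, joining two classes if they are not anticomplete, or belong to some other mark of these types. By Lemma~\ref{lem:attach}(a), $P_1,P_2$ are equal or complete, and so are $Q_1,Q_2$. Hence the other marks avoid these four classes.

\claim{1}{$\Gamma$ has no path from $\{P_1,P_2\}$ to $\{Q_1,Q_2\}$.}

Suppose that it does, and take a shortest one. Choose a bead of signature $\Sigma$, with vertices $a_i\in P_i$ and $b_i\in Q_i$ on its sides. Take a fine limit of these vertices, the classes on the path, and links for the marks it uses. Let $D$ be the bead of $F$ containing the copies at index $0$ of the paths through the chosen bead.

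Let $w$ be an element from an interior class of the path. For some $i$, it is complete to neither $a_i$ nor $b_i$. If it is mixed with some $x\in\{a_1,a_2,b_1,b_2\}$, then by Lemma~\ref{lem:fine}(c), all copies of $x$ lie on one side of $D$. Otherwise, its adjacency to $x$ is already shown by $x^0$. So every copy of $w$ has a nonneighbor on each side of $D$. It also has a neighbor on the side of $x$ whenever $w$ is not anticomplete to $x$. Interior elements of links are anticomplete to $a_i$ and $b_i$ for some $i$.

Choosing copies along the path, we obtain a connected set outside $N[D]$ with neighbors on both sides of $D$, none of whose vertices is complete to either side. Take a shortest path between the sides through this set. Extend it at each end by a vertex of that side nonadjacent to the next vertex of the path. This contradicts Lemma~\ref{lem:attach}(e), and proves (1).

\medskip
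Exchange the component of $\Gamma$ containing $P_1,P_2$, together with the two first slots. The marks become $(\Sigma,P_2,Q_1)$ and $(\Sigma,P_1,Q_2)$, and all other marks stay intact. Thus we can permute the first slots of each signature arbitrarily. We do so until the two slots of every mark coincide.

\medskip\noindent\textbf{Step 2: ports.}
We now process the classes one at a time, round classes first. The aim is that the vertices chosen from a class $P$ agree within each color, and differ between colors. By (R3), (R4), and (\ref{eq:loose}), this already holds if $P$ has at most one port, or has two ports and no double color.

If $P$ has at least three ports, extend the choices for each port to a bijection between $P$ and the colors whose type contains $P$. Fix a port $\sigma$ and two colors whose types contain $P$. If $P$ has exactly two ports, assume that both colors use $\sigma$. We show how to swap the two vertices of $P$ chosen for $\sigma$, leaving the choices at its other ports unchanged. Such swaps achieve the aim; for two ports, this is because of (R4). They do not disturb the classes already processed.

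Suppose first that $P$ is round. Then there are no marks. By Lemma~\ref{lem:extremal}, a color that uses a port of $P$ uses no port of another round class having a double color. So it has not been changed earlier. By the same lemma, we may exchange just the two classes from $\sigma$, along with the two vertices of $P$. This preserves the property in that lemma.

Now let $P$ not be round. By (\ref{eq:loose}), if a mark of the two types contains $P$ or a class of $\sigma$, then that class is rigid for the signature of the mark. Call a mark \emph{free} if it contains $P$. Also call it free if it contains a class of $\sigma$, and the other type has a class of $\sigma$ that is rigid on the same side for its signature. Let $\Gamma$ be the graph on the classes of the two types other than $P$, in which two classes are joined if they are not anticomplete, or belong to a mark that is not free.

\claim{2}{$\Gamma$ has no path from $\sigma$ to another port of $P$.}

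Suppose that it does. Take a vertex $p\in P$, vertices from all classes of the two types, links for the edges of the path that come from marks, and vertices from three ports of $P$ if it has that many. As $P$ is not round, this tuple has a fine limit with no whirl containing $p$. Along the path, elements from $K$ are not complete to $p$, and interior elements of links are anticomplete to $p$. By Lemma~\ref{lem:array}(d), we can therefore extract a virtual hole as in Lemma~\ref{lem:virtual}, say $p,q,z_1,z_2,r$. By that lemma, $P$ has exactly two ports.

So the two types contain classes $Q_1,Q_2\in\sigma$. By symmetry, their elements are complete to $z_1$ and anticomplete to $z_2$. No class of a type is complete to another, so $z_1$ is an interior element of a link. The mark of this link must contain $Q_1$ or $Q_2$, since otherwise $z_1$ would be anticomplete to one of them. Copies of the virtual hole form a hole of length five, so $z_2$ is from $K$, by Lemma~\ref{lem:attach}(d). Hence the copies of the elements from $Q_1$ and $Q_2$ lie on the same side of the bead containing $z_1^0$, opposite to a copy of $z_2$.

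Copies have the same adjacencies as the original tuple. So $Q_1$ and $Q_2$ meet the same side of the bead of the original link. Both are mixed with $P$, and $P$ is not complete to the other class of the mark. By (\ref{eq:loose}), both are rigid. Thus the mark is free, a contradiction. This proves (2).

\medskip
Exchange the component of $\Gamma$ that meets $\sigma$, if there is one, and swap the two vertices of $P$. A mark that is not free stays with its two classes. A free mark follows its class outside $\{P\}\cup\sigma$. Its other class is replaced by the corresponding rigid class of the type in which it ends up. Marks of one type may now share a rigid class, which does not affect Step 2.

No color ever has two marks of the same signature. Indeed, the corresponding classes of two such marks in the two colors are equal or complete. So either both marks change color, or neither does.

When all classes have been processed, give each chosen vertex its color. Distribute the other vertices of each class among the remaining colors whose type contains it. By (R1), this is a $k$-coloring of $G[K]$. A rigid class lies in the corresponding factor of every slot of its signature. So each mark provides a monochromatic pair in its slot, and different slots of one bead get different colors. By Lemma~\ref{lem:slots}(a), the coloring is good.
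\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Decompose the input graph into atoms by~\cite{Tarjan}. Apply Lemma~\ref{lem:theta} to each atom, and decompose each listed graph into atoms again. It remains to find a $k$-coloring of a $k$-colorable $(P_7,C_4,\Theta_3^r)$-free atom, where $r$ is an absolute constant.

We try all choices of the bounded sets $W_0$ and $W_1$, of the set of round classes, and of the plan. There are polynomially many choices. For each, we compute $K$, the fine classes, and the slots. We then apply Lemmas~\ref{lem:match}, \ref{lem:round}, and~\ref{lem:extend} in turn. We abandon a choice if a step cannot be carried out within its time bound, or if the result is not a $k$-coloring.

For the choice that comes from $\varphi$, the plan has a realization, and every realization leads to a $k$-coloring. The only randomized step is the algorithm of Theorem~\ref{thm:MVV}. By repeating each call polynomially many times, we make the total probability of failure at most $1/2$. \qed

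\end{document}
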